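# Nucleation for Glauber evolution in a random field: the lifetime of the metastable phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Glauber dynamics of a finite range Ising ferromagnet on $\mathbb Z^d$, $d\ge3$, at low temperature, in a weak Gaussian random field and a small uniform field $h>0$. Without disorder, the logarithm of the lifetime of the minus phase is of order $h^{-(d-1)}$. We prove that an arbitrarily weak random field lowers this exponent. For $d\ge4$ the lifetime is $\exp(h^{-(d-2)+o(1)})$. For $d=3$ it lies between $\exp(c/h)$ and $\exp(h^{-3/2-o(1)})$. The main step is a bound on the free energy barriers met by a domain wall moving through typical disorder.

## 1. Introduction

We study how long a disordered ferromagnet stays in a metastable phase. The spins interact through a finite range ferromagnetic potential and feel an i.i.d. random field together with a uniform field $h>0$. They start from the value $-1$ and evolve by Glauber dynamics in infinite volume.

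Without disorder the answer is classical. Comets [C] analysed nucleation for Kac potentials in the limit of infinite range. For nearest neighbour interactions at low temperature, Schonmann [S] proved that the logarithm of the lifetime is of order $h^{-(d-1)}$ as $h\downarrow0$. The constant was found for $d=2$ in [SS], and the limit of vanishing temperature was treated in [CM].

With a random field, long range order persists for $d\ge3$ ([BK], [DZ]), but much less is known about the dynamics. Metastability is well understood for the Curie–Weiss model ([MP], [BEGK], [BBI]). For Kac interactions, Benois, Mourragui, Orlandi, Saada and Triolo [BMOST] proved a quenched large deviation principle on finite time intervals, as a first step towards the long time behaviour. The finite range results of [EEGP] concern the regime without long range order. The work closest to ours is that of Bodineau, Graham and Wouts [BGW] on bond dilution. They show that rare regions catalyse nucleation, with an upper bound that remains on the scale $h^{-(d-1)}$.

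Our main result is that a random field changes the exponent itself. It becomes $d-2$ for $d\ge4$, and lies in $[1,3/2]$ for $d=3$.

The exponent comes from a count in the spirit of [IM] and [HF]. Suppose that at each distance $r\le1/h$ from some point the random field has average of order $1/r$. Then a plus droplet can grow from that point up to the critical radius $1/h$. Such a place has probability about $\exp(-h^{-(d-2)})$, much more than the probability of a thermal critical droplet.

The difficulty is that the droplet must then expand through typical disorder, which pins its boundary. Scaling arguments predict pinning barriers of order $1/h$ (see [V], [N]). The general bound at scale $1/h$ is only $h^{-(d-1)}$, which would cancel the gain. We know of no quantitative estimate on the surface tension or the roughness of walls that would improve it.

We therefore avoid the surface tension. We confine a droplet by an auxiliary field $g\le h$ and move it by translating $g$. The field is chosen at a point where the averaged pressure is touched from above by a suitable convex function. This bounds the mean susceptibility as a quadratic form. Gaussian concentration turns this into a bound on the number of spins that have to flip together in any region, and hence on the barriers.

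Several tools are borrowed.

- The joint flip of spins and disorder is due to Ding and Zhuang [DZ], and the coarse graining of sets to Fisher, Fröhlich and Spencer [FFS].
- Comparing free energy fluctuations with the mean response is in the tradition of [AW] and [DEHP].
- Weak Poincaré inequalities are derived from disagreement clusters in [CRV] and [GS]. They are used along a sequence of warm starts in [EEGP] and, with monotonicity, in [GG].
- The lower bound follows the restricted ensemble method of [S].

We do not determine the exponent for $d=3$, where the heuristics above predict $1$. Our setting also differs from that of [BMOST]: the field is Gaussian, the range is fixed, and the temperature and the disorder are small in a way that depends on the interaction.

Section 2 contains the model and the results, and Section 3 the contour estimates. The confining field is constructed in Section 4 and used to move a droplet in Section 5. Sections 6 and 7 prove the upper and the lower bound on the lifetime. Three technical lemmas are proved in the appendices.

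## 2. The model and the main results

**The space of configurations.** Configurations are $\sigma\in\{-1,1\}^{\mathbb Z^d}$, with $d\ge3$. We write $|x|$ for the sup norm and $\Lambda_r=\{x:|x|\le r\}$.

**The disorder.** The variables $\alpha(x)$, $x\in\mathbb Z^d$, are independent standard Gaussians, with law $\mathbb P$ and expectation $\mathbb E$.

**The interaction.** The function $J:\mathbb Z^d\to[0,\infty)$ is symmetric, vanishes at $0$ and for $|x|>r_0$, and satisfies $J_*:=\min_iJ(e_i)>0$. This covers the nearest neighbour model. It also covers, at each fixed large range, Kac potentials with a nonnegative, compactly supported profile that is positive near the origin.

**The energy.** For $\theta\ge0$ and a deterministic field $g$, the formal Hamiltonian is
$$H^g(\sigma)=-\frac12\sum_{x,y}J(x-y)\sigma(x)\sigma(y)-\sum_x\big(\theta\alpha(x)+g(x)\big)\sigma(x).$$
Let $\mu^\pm_{\Lambda,g}$ be the Gibbs measure at inverse temperature $\beta$ with spins $\pm1$ outside $\Lambda$, and $Z^\pm_{\Lambda,g}$ its partition function. The two phases are $\mu^\pm=\lim_r\mu^\pm_{\Lambda_r,0}$, and $m^*=\mathbb E\mu^+(\sigma(0))$.

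**The Glauber dynamics.** The spin at $x$ flips at rate $[1+e^{\beta(H^g(\sigma^x)-H^g(\sigma))}]^{-1}$, where $\sigma^x$ is $\sigma$ flipped at $x$. All processes are built from the same rate one clocks and uniform variables. They are then increasing in the initial configuration, the field and the boundary condition. We denote by $E^\alpha$ the expectation for fixed disorder.

Set
$$a=\max\{d-2,\;3/2\}.$$

**Theorem 2.1.** *There are $\beta_0,\theta_0>0$, depending on $d$ and $J$, such that for $\beta\ge\beta_0$ and $0<\theta\le\theta_0$ we have $m^*\ge3/4$, and the following holds for some $c,C>0$. Let $\sigma_t$ be the process on $\mathbb Z^d$ with field $g\equiv h$, started from $-1$. Let $f$ be a local function, and let $t=t(h)\to\infty$ as $h\downarrow0$.*

*(i) If $t\le\exp(ch^{-(d-2)})$, then $E^\alpha f(\sigma_t)-\mu^-(f)\to0$ in $\mathbb P$-probability.*

*(ii) If $t\ge\exp(h^{-a}|\log h|^C)$, then $E^\alpha f(\sigma_t)-\mu^+(f)\to0$ in $\mathbb P$-probability.*

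Let $m_h(t)=\mathbb EE^\alpha\sigma_t(0)$, and define the lifetime $\tau(h)=\inf\{t:m_h(t)\ge0\}$.

**Corollary 2.2.** *For $d\ge4$,*
$$\lim_{h\downarrow0}\frac{\log\log\tau(h)}{\log(1/h)}=d-2 .$$
*For $d=3$, all limit points of this ratio lie in $[1,3/2]$.*

Throughout we use the scales
$$L=\log(1/h),\qquad s=L^5,\qquad R=s^2/h,$$
and we ignore integer parts. The upper bound rests on the next result, which bounds the speed of the wall from below.

**Theorem 2.3.** *Under the same assumptions there is $T\le\exp(h^{-a}L^C)$ with the following property. If $\sigma_0=+1$ on $\Lambda_{10R}$, then the process with field $h$ satisfies*
$$\liminf_{h\downarrow0}\;\inf_{n\ge0}\;\mathbb EE^\alpha\sigma_{(2n+1)T}(60nRe_1)\ge m^*.$$

**Conventions.** We take $h$ small, $\beta_0\ge1$ and $\theta_0\le1$. Constants do not depend on $h$, and $A\lesssim B$ means $A\le L^CB$. A quantity is *negligible* if it is $o(h^k)$ for every $k$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability under the joint law of the disorder and all other randomness. Such estimates are uniform in the choices involved, so we may intersect polynomially many of them.

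We use three standard facts about a standard Gaussian vector $\alpha$ (see [L], [P]):

- (G1) If $F$ is $1$-Lipschitz, then $\mathbb P(|F-\mathbb EF|>u)\le2e^{-u^2/2}$.
- (G2) For every measurable set $\mathcal B$, $\mathbb P(\operatorname{dist}_2(\alpha,\mathcal B)\ge u)\le e^{-u^2/4}/\mathbb P(\mathcal B)$.
- (G3) For smooth $F$ and $p\ge2$, $\|F-\mathbb EF\|_p\le C\sqrt p\,\||\nabla F|\|_p$.

**Reduction to the magnetization.** Let $K_x=x+\Lambda_{s^2/2}$. The law of $\sigma_t$ lies above that of the process with $h=0$, which converges to $\mu^-$. It lies below $\mu^+_{K_0,h}$, which converges to $\mu^+$ because $h|K_0|\to0$. Ordered measures with close one-site means are locally close in total variation. Moreover $E^\alpha\sigma_t(0)$ is nondecreasing in $t$. It therefore suffices to prove
$$\limsup_{h\downarrow0}m_h\big(e^{ch^{-(d-2)}}\big)\le-m^*,\qquad\liminf_{h\downarrow0}m_h\big(e^{h^{-a}L^C}\big)\ge m^*.\tag{2.1}$$

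## 3. Contours and regular configurations

An *edge* is a pair of nearest neighbours, and $\partial A$ is the set of edges with exactly one endpoint in $A$. Two edges are *linked* if their midpoints are within distance $3r_0$. Connectedness of sets of edges refers to this relation.

Let $\sigma$ be constant outside a finite set. Its *contours* are the components of the set of edges with unequal spins. Each contour $\chi$ is the boundary of a unique finite set $\operatorname{Int}\chi$, and
$$\operatorname{diam}\chi\le C|\chi|,\qquad|\operatorname{Int}\chi|\le C|\chi|^{d/(d-1)}.$$
Let $A$ be the symmetric difference of the interiors of some contours. Flipping the spins in $A$ erases exactly these contours. Moreover
$$\sigma(x)\ne\sigma(y)\quad\text{whenever }x\in A,\ y\notin A,\ J(x-y)>0.\tag{3.1}$$
Indeed, a shortest path from $x$ to $y$ crosses $\partial A$ an odd number of times. Its edges are pairwise linked, so it meets only one contour.

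A contour is *large* if $|\chi|\ge s$, and *small* otherwise. Let $\Gamma$ be the union of the large contours, and let $\bar\sigma$ be $\sigma$ with all small contours erased.

For a finite set $A$, define
$$\mathcal G(\sigma,A)=-\sum_{x\in A,\,y\notin A}J(x-y)\sigma(x)\sigma(y)-\sum_{x\in A}g(x)\sigma(x).$$
Let $\alpha^A$ be $\alpha$ with its signs changed in $A$, and put $\Delta_A=\log Z(\alpha^A)-\log Z(\alpha)$, where $Z=Z^\pm_{\Lambda,g}$. Flipping both $\sigma$ and $\alpha$ in $A\subset\Lambda$ multiplies the Boltzmann weight by $e^{2\beta\mathcal G}$. Hence
$$\mu^\pm_{\Lambda,g}\big(\mathcal G(\sigma,A)\ge u\big)\le e^{\Delta_A-2\beta u}.\tag{3.2}$$

For $N\ge3$, let $\mathcal A(n,N)$ be the family of finite sets $A$ such that $\partial A$ is contained in a set of at most $n$ edges having at most $n/(\log N)^4$ components, all of which meet $\Lambda_N$. Put $\kappa=(d-2)/(d-1)$.

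**Lemma 3.1.** *With $C$ depending only on $d$ and $r_0$, we have $|\mathcal A(n,N)|\le e^{Cn}$ and*
$$\mathbb P\Big(\max_{A\in\mathcal A(n,N)}\Delta_A>C\beta\theta n\Big)\le e^{-n^\kappa}.$$
*This remains true if the sum defining $Z$ is restricted to a deterministic set of configurations.*

The proof is in Appendix A.

Fix $\eta>0$, small in terms of $d$ and $J$. Consider $\mu^-_{\Lambda,g}$, where $\Lambda\subset\Lambda_{10R}$ is a box and $|g|\le h$. Call $\sigma$ *regular* if
$$\mathcal G(\sigma,A)\le\eta\,(|G|+sk)\tag{3.3}$$
for every $A\subset\Lambda$ and every set of edges $G\supset\partial A$ with $k$ components, all meeting $\Lambda_{h^{-2}}$.

Apply (3.2) and Lemma 3.1 with $N=h^{-2}$ and $n=|G|+sk\ge s$. For $\beta_0$ large and $\theta_0$ small, the failure probability is at most $\sum_{n\ge s}2e^{-n^\kappa}$. So *$\sigma$ is regular w.o.p.*

**Proposition 3.2.** *A regular configuration has the following properties.*

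*(a) On every segment of $s^2$ sites parallel to $e_1$, at most $s^2/8$ sites have $\sigma\ne\bar\sigma$.*

*(b) In every cube $U$ of side $r\le30R$, the number $|\Gamma\cap U|$ of edges of $\Gamma$ is $\lesssim r^{d-1}$.*

*(c) If $g\le-h/4$ on $(x+\Lambda_R)\cap\Lambda$, then $\bar\sigma(x)=-1$. If $x+\Lambda_R\subset\Lambda$ and $g\ge h/4$ there, then $\bar\sigma(x)=+1$.*

**Proof.** (a) Take the small contours whose interiors meet the segment. Let $n$ be their total size and $A$ the symmetric difference of their interiors, so that $|A|\le Csn$. Together with the segment, prolonged by $Cs$ at both ends, they form a connected set $G$. By (3.1) and (3.3),
$$J_*n-Chsn\le\eta(n+3s^2).$$
Thus $n\le C\eta s^2$. The interiors cover at most $Cn$ sites of the segment, which gives (a) for small $\eta$.

(b) Take $A=\{\bar\sigma=+1\}\cap U$ and $G=\partial U\cup(\Gamma\cap U)$. Every component of $G$ except one is a whole large contour, so $k\le1+|\Gamma\cap U|/s$. By (3.1),
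$$\mathcal G\ge J_*|\Gamma\cap U|-Cr^{d-1}-hr^d,$$
and (3.3) gives the claim.

(c) We prove the first statement; the second follows with the signs exchanged. For $R/2\le r\le R$ put
$$A_r=\{\bar\sigma=+1\}\cap(x+\Lambda_r),\qquad v(r)=|A_r|,\qquad v'(r)=v(r)-v(r-4r_0).$$
Let $n$ be the number of edges of $\partial A_r$ inside $x+\Lambda_r$. There are at most $Cv'(r)$ other edges in $\partial A_r$. All components of $\partial A_r$, except at most $Cv'(r)$ of them, are whole large contours.

Tile $\mathbb Z^d$ by segments as in (a). A segment contained in $A_r$ contributes at least $(\frac78\cdot\frac14-\frac18)hs^2$ to the field term of $\mathcal G$. Any other segment that meets $A_r$ contains an edge of $\partial A_r$. Therefore (3.3), with $G=\partial A_r$, gives
$$(J_*-2\eta-2hs^2)\,n+\tfrac3{32}h\,v(r)\le Cs\,v'(r).$$
It follows that $v(r-4r_0)\le(1-ch/s)\,v(r)$. Iterating, $v(R/2)\le CR^de^{-cs}<1$. $\square$

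When $g=0$, (3.3) excludes large contours. By (a), the average spin in $\Lambda_R$ is then at most $-3/4+o(1)$, and so $m^*\ge3/4$.

Let $m_s=\mathbb E\mu^+_{K_0,0}(\sigma(0))$. Then $m_s\ge m^*$ and $m_s\to m^*$ as $h\downarrow0$. A *spin cluster* is a maximal set of equal spins connected through pairs with $J>0$.

**Lemma 3.3.** *Let $\mu=\mu^-_{\Lambda,g}$ with $|g|\le h$, and let $K_x\subset\Lambda$. Then*
$$\pm\mu(\sigma(x))\ge\pm\mu^\pm_{K_x,g}(\sigma(x))-2\mu(\bar\sigma(x)=\mp1).\tag{3.4}$$
*With $\varepsilon_0=Chs^{2d}$, we also have*
$$|\mathbb E\mu(\sigma(x))|\le m_s+\varepsilon_0,\qquad\pm\mathbb E\mu(\sigma(x))\ge m_s-\varepsilon_0-2\,\mathbb E\mu(\bar\sigma(x)=\mp1).$$

**Proof.** Suppose $\bar\sigma(x)=+1$ and $\sigma(x)=-1$. Then $x$ lies in the interior of a small contour, and by (3.1) so does its spin cluster. That cluster therefore stays inside $K_x$.

Reveal the minus clusters that meet $K_x^c$. The unrevealed sites have plus boundary conditions in a subset of $K_x$, so monotonicity gives (3.4). The other sign is symmetric.

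The remaining bounds follow from $\mu^-_{K_x,g}\preceq\mu\preceq\mu^+_{K_x,g}$, where $\preceq$ is stochastic order. Removing $g$ in $K_x$ changes these means by at most $Ch|K_x|$. $\square$

## 4. The confining field

In this section and the next, $\Lambda=\Lambda_{10R}$ and
$$b=L^3h^{-2/d},\qquad q=\frac h{100L},\qquad\lambda=\frac hb,\qquad\bar W=h^{-(d-1)-2/d}.$$
The length $b$ will bound the width of the wall. Up to powers of $L$, the corresponding volume $bR^{d-1}$ is $\bar W$.

Let $\rho_i(x)=\prod_j(1-|x_j/b-i_j|)_+$, where $i$ ranges over the set $I$ of indices for which $\rho_i$ does not vanish on $\Lambda$. These functions sum to $1$ on $\Lambda$. Put $n_i=\sum_{x\in\Lambda}\rho_i(x)$.

We identify $\varphi\in\mathbb R^I$ with the function $\sum_i\varphi_i\rho_i$. For any function $\varphi$, write $M_\varphi=\sum_{x\in\Lambda}\varphi(x)\sigma(x)$, and write $M_U$ when $\varphi=\mathbf 1_U$. For a cube $U$, let $\rho_U$ be the sum of the $\rho_i$ whose supports meet $U$.

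Let $g_0$ equal $h/2$ for $|x|\le2R$ and $-h/2$ for $|x|\ge3R$, and be affine in $|x|$ in between. Set $k_i=b/R$ if the support of $\rho_i$ is at distance at least $s^2$ from $\Lambda^c$, and $k_i=1$ otherwise. Define
$$P(\varphi)=\beta^{-1}\mathbb E\log Z^-_{\Lambda,g_0+\varphi},\qquad\Psi_i(y)=m_sq\log\cosh\frac yq+\frac{k_iy^2}{2q}.$$
The function $P$ is convex. **Let $u$ maximize $P(u)-\sum_in_i\Psi_i(u_i)$ over $[-h/8,h/8]^I$, and set $g=g_0+u$.**

The field $g$ is deterministic and $|g|\le h$. It varies by at most $\lambda$ between neighbouring sites of $\Lambda$. Write
$$\nu_\varphi=\mu^-_{\Lambda,g+\varphi},\qquad\nu=\nu_0,\qquad\langle\cdot\rangle_\varphi=\mathbb E\nu_\varphi(\cdot),\qquad\langle\cdot\rangle=\langle\cdot\rangle_0.$$
Finally, put
$$m_i=\frac{\langle M_{\rho_i}\rangle}{n_i},\qquad w_i=\cosh^{-2}(u_i/q)+k_i,\qquad\mathcal Q(\varphi)=\frac4q\sum_in_iw_i\varphi_i^2 .$$

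**Lemma 4.1.** *We have $|u_i|<h/16$ and*
$$w_i\le4(m_s-|m_i|)_++CLk_i.\tag{4.1}$$
*For $\varphi\in\mathbb R^I$ with $\max_i|\varphi_i|\le q$,*
$$0\le P(u+\varphi)-P(u)-\langle M_\varphi\rangle\le\mathcal Q(\varphi).\tag{4.2}$$
*For $\varphi,\psi\in\mathbb R^I$ bounded by $q/2$,*
$$|\langle M_\psi\rangle_\varphi-\langle M_\psi\rangle|\le2\mathcal Q(\varphi)+2\mathcal Q(\psi).\tag{4.3}$$

**Proof.** If $|u_i|\ge h/16$, then $|\Psi_i'(u_i)|\ge m_s-2h^{12}+6Lk_i$. This exceeds $|m_i|$, by Lemma 3.3 when $k_i=b/R$ and trivially when $k_i=1$. Moving $u_i$ towards $0$ would then increase the function being maximized, which is impossible.

The maximum is thus interior, and $m_i=\Psi_i'(u_i)$. This gives $m_s(1-|\tanh(u_i/q)|)\le m_s-|m_i|+7Lk_i$, and (4.1) follows.

The lower bound in (4.2) is convexity. For the upper bound, maximality gives
$$P(u+\varphi)-P(u)\le\sum_in_i[\Psi_i(u_i+\varphi_i)-\Psi_i(u_i)],$$
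and $\Psi_i''\le e^2w_i/q$ within distance $q$ of $u_i$.

Finally, convexity gives $\pm\langle M_\psi\rangle_\varphi\le P(u+\varphi\pm\psi)-P(u+\varphi)$. By (4.2), the right side is at most $\pm\langle M_\psi\rangle+\mathcal Q(\varphi\pm\psi)$. This proves (4.3). $\square$

The next lemma bounds quenched fluctuations by mean responses. Its proof is in Appendix B.

**Lemma 4.2.** *Let $\varphi$ be deterministic, let $0<\delta\le h$, and let $M=M_\rho$ with $0\le\rho\le1$. Outside a set of environments of probability at most $e^{-L^4/5}$, the following holds with $\nu_\varphi$-probability at least $1-2e^{-L^4}$:*
$$\langle M\rangle_{\varphi-2\delta}-2L^4\delta^{-2}\le M\le\langle M\rangle_{\varphi+2\delta}+2L^4\delta^{-2}.$$

We now show that the weights $w_i$ are concentrated on a thin wall. Let $W(r)$ be the maximum of $\sum_{i:\,bi\in U}n_iw_i$ over cubes $U$ of side $r$. The total weight is $W=W(30R)$.

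For $\ell\ge b$, let $\mathcal D_\ell$ be the family of cubes of side $4\ell$, with corners in $\ell\mathbb Z^d$, contained in $\Lambda_{10R-\ell}$. Call $D\in\mathcal D_\ell$ *decided* if at least one of the events $\{M_D\ge|D|/4\}$ and $\{M_D\le-|D|/4\}$ has probability at most $h$ under $\mathbb E\nu$.

**Lemma 4.3.** *We have $W\lesssim\bar W$. For $b\le\ell\le r\le30R$,*
$$W(r)\lesssim\ell r^{d-1}+(b/\ell)^d\,\bar W.\tag{4.4}$$
*If every cube of $\mathcal D_\ell$ is decided, the last term can be omitted.*

**Proof.** *Decided cubes.* Suppose that $\{M_D\le-|D|/4\}$ has probability at most $h$; the other case is symmetric. For a regular configuration outside this event, Proposition 3.2(a) shows that $\bar\sigma=+1$ on at least $|D|/8$ sites of $D$. The isoperimetric inequality in a cube then gives
$$|\{\bar\sigma=-1\}\cap D|\le C\ell\,|\Gamma\cap D|.$$
By (4.1) and Lemma 3.3, the indices $i$ whose supports lie in $D$ satisfy
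$$\sum_in_iw_i\le C\ell\,\langle|\Gamma\cap D|\rangle+C(\varepsilon_0+Lb/R)\,|D|.$$

Fix a cube $U$ of side $r$, and sum over the decided cubes that meet $U$. By Proposition 3.2(b), the total is $\lesssim\ell r^{d-1}$.

An index whose support lies in no cube of $\mathcal D_\ell$ is within distance $C\ell$ of $\Lambda^c$. Since $w_i\le2$, these indices contribute at most $C\ell r^{d-1}$. The remaining contribution is at most twice the total volume $V_0$ of the undecided cubes that meet $U$. This proves the last assertion of the lemma.

*Undecided cubes.* Take $\delta_1=10L^2\ell^{-d/2}$, so that $\delta_1/q\le L^{-1}(b/\ell)^{d/2}$. By Lemma 4.2, an undecided cube satisfies
$$\langle M_D\rangle_{2\delta_1}-\langle M_D\rangle_{-2\delta_1}\ge|D|/4.$$
Every spin has a mean increasing in the field, and the cubes have bounded overlap. Let $\rho=\rho_{U'}$, where $U'$ is $U$ enlarged by $4\ell$. Then (4.3), with $\psi=c_0q\rho$, gives
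$$V_0\le C\big(\langle M_\rho\rangle_{2\delta_1}-\langle M_\rho\rangle_{-2\delta_1}\big)\le Cc_0^{-1}(\delta_1/q)^2\,W+Cc_0\,W(r).$$
Choose the constant $c_0$ small, take the maximum over $U$, and absorb the last term. We obtain
$$W(r)\le L^C\ell r^{d-1}+CL^{-2}(b/\ell)^d\,W.$$
The choice $\ell=b$, $r=30R$ gives $W\lesssim\bar W$. Then (4.4) follows. $\square$

Set
$$\delta=\begin{cases}h^{1+2/d},&d\ge4,\\ h^{11/9},&d=3,\end{cases}\qquad\quad V=\frac{\delta\bar W}h=\begin{cases}h^{-(d-1)},&d\ge4,\\ h^{-22/9},&d=3.\end{cases}$$
In both cases $\lambda\le\delta$ and $\delta^{-2}\le V$.

**Lemma 4.4.** *Let $U$ be a cube of side $r\ge b$. Suppose that $W(r)\lesssim\omega\bar W$ for some $\omega\ge L^4(\delta/h)^2$. Then w.o.p., both under $\nu$ and under $\nu_{-\lambda}$,*
$$|M_{\rho_U}-\langle M_{\rho_U}\rangle|\lesssim V\sqrt\omega.$$

**Proof.** Write $\rho=\rho_U$ and $M=M_\rho$. Let $y\in\{0,-\lambda\}$ and $t=\pm\delta/\sqrt\omega$, so that $|t|\le h/L^2$. Define
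$$X(\alpha)=(\beta t)^{-1}\log\nu_y(e^{\beta tM}).$$
By Markov's inequality, w.o.p. $\pm(M-X)\le L^2/|t|\le L^2V\sqrt\omega$. It remains to compare $X$ with $\langle M\rangle$.

We have $\mathbb EX=[P(u+y+t\rho)-P(u+y)]/t$. So (4.2) gives
$$|\mathbb EX-\langle M\rangle|\le\frac{\mathcal Q(y+t\rho)+\mathcal Q(y)}{|t|}\lesssim\frac{\delta^2\bar W}{h|t|}=V\sqrt\omega.$$

Next,
$$\frac{\partial X}{\partial\alpha(x)}=\frac\theta t\big[\nu_{y+t\rho}(\sigma(x))-\nu_y(\sigma(x))\big].$$
The brackets all have the same sign and are bounded by $2$. Hence
$$|\nabla X|^2\le2S/t^2,\qquad S=|\nu_{y+t\rho}(M_\Lambda)-\nu_y(M_\Lambda)|.$$
For $\varphi=y$ and $\varphi=y+t\rho$, inequality (4.3) with $\psi\equiv\delta$ gives
$$|\langle M_\Lambda\rangle_{\varphi\pm2\delta}-\langle M_\Lambda\rangle|\lesssim\delta\bar W/h=V.$$
By Lemma 4.2, $S\lesssim V+\delta^{-2}\le2V$ outside a set of probability $2e^{-L^4/5}$. Always $S\le2|\Lambda|$.

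Now apply (G3) with $p=L^2$. It gives
$$\|X-\mathbb EX\|_p\lesssim\sqrt V/|t|\le V\sqrt\omega.$$
By Markov's inequality, $|X-\mathbb EX|\lesssim V\sqrt\omega$ outside a set of probability $e^{-L^2}$. $\square$

**Proposition 4.5.** *Let $r_*=h^{-a/(d-1)}$, and let $U$ be a cube of side $r\in[r_*,30R]$. Then w.o.p., both under $\nu$ and under $\nu_{-\lambda}$,*
$$|M_{\rho_U}-\langle M_{\rho_U}\rangle|\lesssim r\,h^{-a}.$$

**Proof.** *Case $d\ge4$.* For $r\le R$, take $\ell=b(R/r)^{1/2}$ in (4.4). If this $\ell$ exceeds $r$, use instead $W(r)\le Cr^d\le C\ell r^{d-1}$. In both cases
$$W(r)\lesssim\bar W\big[(r/R)^{d-3/2}+(r/R)^{d/2}\big]\lesssim(hr)^2\,\bar W.$$
For $r>R$ the same bound follows from $W\lesssim\bar W$.

We have $hr\ge h^{1/(d-1)}\gg L^2h^{2/d}$. So Lemma 4.4 applies with $\omega=(hr)^2$, and $V\sqrt\omega=rh^{-(d-2)}$.

*Case $d=3$.* Here $\bar W=h^{-8/3}$ and $\delta/h=h^{2/9}$. Take $\ell=r_*=h^{-3/4}$. Trivially
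$$W(4\ell)\le C\ell^3=Ch^{5/12}\,\bar W.$$
Since $5/12<4/9$, Lemma 4.4 applies with $\omega=h^{5/12}$. For $D\in\mathcal D_\ell$ it bounds the fluctuations of $M_{\rho_D}$ by $L^Ch^{-161/72}$, which is $o(\ell^3)$ because $\ell^3=h^{-162/72}$. Also $|M_{\rho_D}-M_D|\le Cb\ell^2=o(\ell^3)$.

So every cube of $\mathcal D_\ell$ is decided, and Lemma 4.3 gives $W(r)\lesssim\ell r^2$. Apply Lemma 4.4 again, with $\omega=\ell r^2/\bar W$. This yields $V\sqrt\omega=rh^{-107/72}\le rh^{-3/2}$. $\square$

## 5. Transport of a droplet

Let $\mu$ be a Gibbs measure in a subset of $\Lambda$, and let $\sigma,\sigma'$ be independent samples of $\mu$. Consider the pairs $\{x,y\}$ with
$$\sigma(x)=\sigma(y)=-\sigma'(x)=-\sigma'(y).$$
Open each of them independently with probability $1-e^{-4\beta J(x-y)}$. The components of $\{\sigma\ne\sigma'\}$ under the open pairs are the *disagreement clusters*. Let $\mathcal E$ be the Dirichlet form of the Glauber dynamics of $\mu$.

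**Lemma 5.1.** *(a) For $\rho\ge0$, the probability that some disagreement cluster $S$ has $\sum_{x\in S}\rho(x)\ge v$ is at most*
$$2\,\mu\otimes\mu\big(|M_\rho(\sigma)-M_\rho(\sigma')|\ge2v\big).$$

*(b) Suppose that all local fields are bounded by $2L$, and let $B\ge1$. Let $\epsilon$ be the probability that, for some $r$, a disagreement cluster has more than $Br$ sites in a cube of side $r$. Then for every $f$,*
$$\operatorname{Var}_\mu f\le e^{CBL^2}\mathcal E(f,f)+\epsilon\,(\max f-\min f)^2.$$

The proof is in Appendix B.

For a time $T$, let $\zeta(x)$ be the spin at $x$, at time $T$, of the process in $K_x$ with field $h$ and with initial and boundary values $+1$. We use three properties of $\zeta$.

- By monotonicity, $\zeta$ dominates at time $T$ every process whose field is at most $h$.
- For the same reason, $\mathbb EE^\alpha\zeta(x)\ge m^*$.
- If all $|\alpha(y)|\le L$ in $K_x$, the process in $K_x$ mixes in time $\exp(CL|K_x|)$. So for $T\ge e^{1/h}$, the mean of $\zeta(x)$ differs negligibly from $\mathbb E\mu^+_{K_x,h}(\sigma(x))$.

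**Proposition 5.2.** *Let $T=\exp(h^{-a}L^C)$ with $C$ large. Let $\xi_t$ be the process in $\Lambda_{200R}$ with field $h$, minus boundary conditions and initial law $\nu$. Then w.o.p. $\xi_T=\zeta$ on $\Lambda_{100R}$.*

**Proof.** Let $\nu^x$ be the Gibbs measure in $x+\Lambda$ with field $g(\cdot-x)$ and minus boundary conditions. We may assume that $|\alpha|\le L$ in $\Lambda_{200R}$.

*Step 1: a path of measures.* Let $e$ be a unit lattice vector. Since $g(\cdot+e)\ge g-\lambda$,
$$\nu^{-e}\succeq\mu_0:=\mu^-_{\Lambda\cap(\Lambda-e),\,g-\lambda}.$$
Add the missing sites of $\Lambda$ one at a time. Then raise the field from $g-\lambda$ to $g$ in $|\Lambda|$ equal steps. This gives measures $\mu_0,\dots,\mu_n=\nu$ with $n\le2|\Lambda|$ and $d\mu_j/d\mu_{j+1}\le e^{CL}$. With $\Lambda^\circ=\Lambda_{10R-1}$, they all satisfy
$$\mu^-_{\Lambda^\circ,g-\lambda}\preceq\mu_j\preceq\nu.$$

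*Step 2: their fluctuations.* By Proposition 3.2(c), under $\nu_{-\lambda}$ we have w.o.p. $\bar\sigma=-1$ on $\Lambda\setminus\Lambda^\circ$. The plus clusters that meet this layer then have diameter at most $Cs$.

Reveal these clusters in a monotone coupling of $\nu_{-\lambda}$ with $\mu^-_{\Lambda^\circ,g-\lambda}$. On their outer boundary both configurations are $-1$, so the two can be made equal elsewhere. The resulting change in $M_{\rho_U}$ is at most $Csr^{d-1}\lesssim rh^{-a}$.

Now $M_{\rho_U}$ is increasing. Hence the bound of Proposition 4.5 holds under every $\mu_j$.

By Lemma 5.1(a), w.o.p. every disagreement cluster of $\mu_j$ has $\lesssim rh^{-a}$ sites in every cube of side $r\ge r_*$. For $r<r_*$ this is automatic, since $r^d\le rh^{-a}$. Lemma 5.1(b) therefore holds for $\mu_j$ with a constant $T_0=\exp(h^{-a}L^C)$ and an error $\epsilon_j(\alpha)$ of negligible mean.

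*Step 3: one unit step.* Start the dynamics of $\mu_{j+1}$ from $\mu_j$, and let $f_t$ be the density of its law with respect to $\mu_{j+1}$. We have $\frac d{dt}\operatorname{Var}f_t=-2\mathcal E(f_t,f_t)$ and $0\le f_t\le e^{CL}$. Therefore
$$\operatorname{Var}f_t\le e^{CL}\big(e^{-2t/T_0}+\epsilon_{j+1}\big).$$
At time $L^2T_0$, the distance to $\mu_{j+1}$ in total variation has negligible mean.

These dynamics have fields at most $h$ and smaller domains than $\xi$, so $\xi$ dominates them. Suppose that $\xi$ dominates a sample of $\nu^{-e}$ at some time. Then w.o.p. it dominates a sample of $\nu^0$ after a further time $2|\Lambda|L^2T_0$.

*Step 4: conclusion.* By translation invariance of $\mathbb P$, we can repeat Step 3 along a lattice path. We may also wait at any point, by stationarity. So for each $x\in\Lambda_{100R}$, w.o.p. $\xi_{T/2}$ dominates a sample of $\nu^x$.

Let $\nu'$ be $\nu^x$ with the field raised to $h$ on $K_x$. Its density with respect to $\nu^x$ lies in $[1/2,2]$. It therefore satisfies the same weak Poincaré inequality up to constants. As in Step 3, w.o.p. $\xi_T$ dominates a sample of $\nu'$.

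By Proposition 3.2(c), w.o.p. $\bar\sigma(x)=+1$ under $\nu'$. Then (3.4) shows that the mean of $\xi_T(x)$ is at least $\mathbb E\mu^+_{K_x,h}(\sigma(x))$, up to a negligible error. Thus $\xi_T(x)\le\zeta(x)$ have negligibly different means. A union bound over $x$ ends the proof. $\square$

## 6. Upper bound

Let $\zeta_n$ be defined like $\zeta$, using the time interval $[(n-1)T,nT]$. It dominates the stationary process of $\nu^x$ at time $nT$. In particular it dominates a sample of $\nu^x$ which, given $\alpha$, is independent of the later updates.

We use the following standard result, which follows from [LSS] and the contour argument of [Du]. Consider a site percolation with a fixed range of dependence on $\{(i,j):i+j\text{ even}\}$, with oriented edges $(i,j)\to(i+1,j\pm1)$. As the probability of being open tends to $1$, so does the probability of an open path from $(1,1)$ to $(2n+1,1)$, uniformly in $n$.

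**Proposition 6.1.** *Consider a process on $\mathbb Z^d$ with a field at least $h$, whose initial configuration dominates a sample of $\nu$. Then the mean of $\sigma_{(2n+1)T}(60nRe_1)$ is at least $m^*-o(1)$, uniformly in $n$.*

**Proof.** Put $x_{ij}=30R\,[(i-1)e_1+(j-1)e_2]$. For $i\ge1$, consider the process in $x_{ij}+\Lambda_{200R}$ with field $h$ and minus boundary conditions. Start it at time $iT$ from $\zeta_i$ on $x_{ij}+\Lambda$ and from $-1$ elsewhere. Call $(i,j)$ open if, at time $(i+1)T$, this process dominates $\zeta_{i+1}$ on $x_{ij}+\Lambda_{100R}$.

By Proposition 5.2, each site is open w.o.p. The event depends only on the disorder and the updates in $x_{ij}+\Lambda_{201R}$, so the range of dependence is fixed.

By Proposition 5.2 again, w.o.p. $\sigma_T\ge\zeta_1$ on $\Lambda$. By monotonicity, the inequality $\sigma_{iT}\ge\zeta_i$ on $x_{ij}+\Lambda$ propagates along open paths. So with probability $1-o(1)$ we have $\sigma_{(2n+1)T}\ge\zeta_{2n+1}$ at the site $60nRe_1$. The right side has mean at least $m^*$. $\square$

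Theorem 2.3 is a special case. We next construct the nucleus.

Let $h_k=2^kh$ for $0\le k\le k_0$, where $h_{k_0}$ is within a factor $2$ of $h^{1/(2d)}$. Let $R_k$, $T_k$ and $\nu^{(k)}$ be the objects associated with the field $h_k$. Define
$$f=\max_{1\le k\le k_0}h_k\mathbf 1_{\Lambda_{200R_k}}.$$
Since $d\ge3$,
$$\|f\|_2^2\le C\sum_kh_k^2R_k^d\lesssim h^{-(d-2)}.\tag{6.1}$$

**Lemma 6.2.** *The process with field $h+f$, started from $-1$, dominates w.o.p. a sample of $\nu$ at a deterministic time that is at most $CLT$.*

**Proof.** The domain of $\nu^{(k_0)}$ has $\lesssim h^{-1/2}$ sites. So w.o.p. its dynamics mixes in time $\exp(h^{-1/2}L^C)$, and at time $T$ our process dominates w.o.p. a sample of $\nu^{(k_0)}$.

Suppose that it dominates a sample of $\nu^{(k)}$, with $k\ge1$. Its field is at least $h_k$ on $\Lambda_{200R_k}$. By Proposition 5.2, after a further time $T_k\le T$ it dominates on $\Lambda_{100R_k}$ the configuration $\zeta$ associated with $h_k$. This configuration dominates a sample of $\nu^{(k-1)}$, because $10R_{k-1}\le100R_k$ and $h_{k-1}\le h_k$.

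There are at most $CL$ such steps. The error in step $k$ is negligible in $h_k$, hence in $h$. $\square$

**Proof of Theorem 2.1(ii).** Let $N=\exp(2\|f\|_2^2/\theta^2)$, and put $x_j=-600jRe_1$ for $1\le j\le N$. Let $\mathbb P_j$ be the law of $\alpha+f(\cdot-x_j)/\theta$, and let $\tilde{\mathbb P}=N^{-1}\sum_j\mathbb P_j$. The shifts have disjoint supports, so
$$\mathbb E\Big(\frac{d\tilde{\mathbb P}}{d\mathbb P}-1\Big)^2=\frac{e^{\|f\|_2^2/\theta^2}-1}N\longrightarrow0.$$
We may therefore compute $m_h(t)$ under $\tilde{\mathbb P}$, with an error $o(1)$ that is uniform in $t$.

Under $\mathbb P_j$, the process has standard disorder and deterministic field $h+f(\cdot-x_j)$. By Lemma 6.2 and Proposition 6.1, the spin at the origin has mean at least $m^*-o(1)$ at some time not exceeding $C(L+N)T$, uniformly in $j$. The mean is nondecreasing in time, so this also holds at time $C(L+N)T$.

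By (6.1) and $a\ge d-2$, that time is at most $\exp(h^{-a}L^C)$. This is the second inequality in (2.1). $\square$

## 7. Lower bound

**Proof of Theorem 2.1(i).** Let $t=\exp(ch^{-(d-2)})$ and $\Lambda=\Lambda_{t^2}$. Up to time $t$, with probability $1-o(1)$, no chain of updates carries information from $\Lambda^c$ to the origin. We may thus work in $\Lambda$ with minus boundary conditions.

Let $n_0=c_1h^{-(d-1)}$. Let $\Omega$ be the set of configurations all of whose contours have size at most $n_0$, and let $\hat\mu=\mu^-_{\Lambda,h}(\cdot\mid\Omega)$. For $c_1$ small, a contour with $|\chi|\le n_0$ satisfies
$$\mathcal G(\sigma,\operatorname{Int}\chi)\ge J_*|\chi|-Ch|\chi|^{d/(d-1)}\ge J_*|\chi|/2.$$
Erasing a contour maps $\Omega$ into itself. As in (3.2),
$$\hat\mu(\chi\text{ is a contour})\le\exp\big(\hat\Delta_{\operatorname{Int}\chi}-\beta J_*|\chi|\big),$$
where $\hat\Delta$ refers to the partition function restricted to $\Omega$. Lemma 3.1, with $N=3$ and translated to $x$, now gives
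$$\mathbb E\hat\mu(\text{some contour of size }n\text{ has an edge at }x)\le2e^{-n^\kappa}.\tag{7.1}$$

By monotonicity, we may start the process from $\hat\mu$ instead of $-1$. Until it first leaves $\Omega$, it coincides with the dynamics restricted to $\Omega$, for which $\hat\mu$ is stationary.

A single flip merges a bounded number of contours. So an exit is possible only from a configuration with a contour of size at least $n_0/C$. By (7.1), the probability of an exit before time $t$ is at most
$$Ct\,|\Lambda|^2\exp(-c_2h^{-(d-2)}).$$
This tends to $0$ for $c$ small. Hence $m_h(t)\le\mathbb E\hat\mu(\sigma(0))+o(1)$.

By (7.1), w.o.p. no large contour surrounds the origin or comes within distance $s^2$ of it. Then $\bar\sigma(0)=-1$, and every modification of the spins in $K_0$ remains in $\Omega$. The last property depends only on the spins outside $K_0$. When it holds, the conditional law of $\hat\mu$ in $K_0$ is an unrestricted Gibbs measure. The proof of Lemma 3.3 therefore applies, and gives
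$$\mathbb E\hat\mu(\sigma(0))\le-m_s+o(1).$$
This is the first inequality in (2.1). $\square$

## 8. Appendix A

**Proof of Lemma 3.1.** *Increments.* Let $A,A'$ be finite sets and put $D=A\triangle A'$. Condition on $\alpha$ outside $D$. The variable $\Delta_A-\Delta_{A'}$ is then an odd function of $\alpha|_D$, with Lipschitz constant at most $2\beta\theta|D|^{1/2}$. By (G1),
$$\mathbb P(|\Delta_A-\Delta_{A'}|>u)\le2\exp\big(-u^2/(8\beta^2\theta^2|D|)\big).\tag{8.1}$$

*Coarse graining.* For $A\in\mathcal A(n,N)$, let $A_j$ be the union of the dyadic cubes of side $2^j$ that are at least half filled by $A$. Thus $A_0=A$. The isoperimetric inequalities in a cube and in $\mathbb Z^d$ give three facts.

- $|A\triangle A_j|\le C2^jn$.
- $A_j$ is empty at a scale $j=j_*$ with $2^{j_*(d-1)}$ of order $n$.
- If exactly one of two adjacent cubes belongs to $A_j$, their union contains at least $c2^{j(d-1)}$ edges of $\partial A$.

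So the boundary of $A_j$ has at most $Cn2^{-j(d-1)}\le p:=Cn4^{-j}$ faces. Each face lies within distance $C2^j$ of the set $G\supset\partial A$ that appears in the definition of $\mathcal A(n,N)$.

*Counting.* Keep at most $k'=\min\{n/(\log N)^4,p\}$ components of $G$, so that every face is still near one of them. A component with $m$ edges is covered by a connected family of at most $C(1+m4^{-j})$ grid cubes of side $4^j$. The retained components are thus covered by at most $Cp$ such cubes, forming at most $k'$ connected families that meet $\Lambda_N$.

There are at most $(CN)^{dk'}C^p$ such covers. Given the cover, there are at most $(C2^{jd})^p$ choices for the faces, and the faces determine $A_j$. Moreover
$$k'\log N\le\big(n/(\log N)^4\big)^{1/4}p^{3/4}\log N\le Cn2^{-3j/2}.$$
Hence the number of possible sets $A_j$ is at most $\exp(Cn2^{-3j/2})$. The case $j=0$ is the first assertion.

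*Chaining.* Take
$$u_j=C_1\beta\theta n\big(2^{-j/4}+2^{(j-j_*)/4}\big),\qquad0\le j<j_*.$$
For $C_1$ large, (8.1) and a union bound show that some pair $(A_j,A_{j+1})$ has $|\Delta_{A_j}-\Delta_{A_{j+1}}|>u_j$ with probability at most
$$2\exp\big(-cC_1^2\,n\,2^{-(j+j_*)/2}\big).$$
Since $n2^{-j_*}\ge cn^\kappa$, the sum of these bounds over $j$ is at most $e^{-n^\kappa}$. Finally, $\sum_ju_j\le C\beta\theta n$. $\square$

## 9. Appendix B

**Proof of Lemma 4.2.** We prove the upper bound; the lower one is symmetric. We display the dependence on the disorder by a superscript. Let
$$F(\alpha)=\nu^\alpha_{\varphi+2\delta}(M),\qquad\mathcal B=\{F\le\mathbb EF+1\}.$$
Since $|F|\le|\Lambda|$, we have $\mathbb P(\mathcal B)\ge1/(2|\Lambda|+1)$. By (G2), outside a set of probability $\frac12e^{-L^4/5}$ there is $\alpha'\in\mathcal B$ with $\|\alpha-\alpha'\|_2\le L^2$.

Put $v=(\theta(\alpha-\alpha')-\delta)_+$. Then $\theta\alpha\le\theta\alpha'+\delta+v$. The inequality $y-\delta\le y^2/(4\delta)$ gives $\|v\|_1\le L^4/(4\delta)$. By monotonicity, for every $z$,
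$$\nu^\alpha_\varphi(M\ge z)\le e^{2\beta\|v\|_1}\,\nu^{\alpha'}_{\varphi+\delta}(M\ge z).$$
By convexity and monotonicity,
$$\log\nu^{\alpha'}_{\varphi+\delta}(e^{\beta\delta M})\le\beta\delta\,\nu^{\alpha'}_{\varphi+\delta+\delta\rho}(M)\le\beta\delta F(\alpha').$$
For $z=\mathbb EF+1+L^4\delta^{-2}$, Markov's inequality now gives
$$\nu^\alpha_\varphi(M\ge z)\le e^{-\beta L^4/(2\delta)}\le e^{-L^4}.\qquad\square$$

**Proof of Lemma 5.1.** Put $\sigma^+=(\sigma+\sigma')/2$ and $\sigma^-=(\sigma-\sigma')/2$, and let $O$ be the set of open pairs. For fixed $\sigma^+$, the variable $\sigma^-$ is an Ising model on $\{\sigma\neq\sigma'\}$ with couplings $2\beta J$ and no field. The joint weight of $(\sigma,\sigma',O)$ is therefore a function of $\sigma^+$ multiplied by
$$\prod_{\{x,y\}\in O}\big(e^{4\beta J(x-y)}-1\big)\,\mathbf 1\{\sigma^-(x)=\sigma^-(y)\}.\tag{9.1}$$

(a) Given $\sigma^+$ and $O$, the signs of $\sigma^-$ on the clusters are independent and uniform. The difference $M_\rho(\sigma)-M_\rho(\sigma')$ is twice the signed sum of the $\rho$-masses of the clusters. With probability at least $1/2$, the sum of the other terms does not have the opposite sign to the largest one. This proves (a).

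(b) Let $S$ be a set with at most $Br$ sites in every cube of side $r$. We order $S$ recursively. Cut the current box across its longest side, in the middle third, so that at most $CB$ sites of $S$ lie within distance $r_0$ of the cut. List one part and then the other, and stop at boxes of bounded size.

The recursion has depth at most $CL$. So every initial segment of $S$ is joined to the rest of $S$ by at most $n=CBL$ interacting pairs.

Suppose that all clusters satisfy this volume bound. Exchange the values of $\sigma$ and $\sigma'$ one site at a time. Treat the clusters successively in a fixed order, and use the order above within each cluster. This takes $\sigma$ to $\sigma'$ in at most $|\Lambda|$ flips.

Just before the exchange at a site $x$, let $F\subset O$ be the set of open pairs with exactly one exchanged endpoint. Then $|F|\le n$. By (9.1), the current pair of configurations, together with $O\setminus F$, has weight at least $e^{-Cn}$ times the original weight. The original triple is determined by this new triple, $F$ and $x$. There are at most $(C|\Lambda|)^n$ choices of $F$.

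Now use $\operatorname{Var}_\mu f=\frac12\mu\otimes\mu\big[(f(\sigma)-f(\sigma'))^2\big]$ and the Cauchy–Schwarz inequality along the path. We obtain
$$\operatorname{Var}_\mu f\le|\Lambda|\,(C|\Lambda|)^n\,e^{Cn}\sum_x\mu\big[(f(\sigma^x)-f(\sigma))^2\big]+\epsilon\,(\max f-\min f)^2.$$
The flip rates are at least $e^{-CL}$, and (b) follows. $\square$
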